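\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\hn}{\widehat{\mathfrak n}}\newcommand{\brho}{\overline\rho}
\newcommand{\bU}{\mathbf U}\newcommand{\sE}{\mathsf E}\newcommand{\sq}{\mathsf q}
\newcommand{\sfb}{\mathsf b}\newcommand{\sh}{\mathsf h}\newcommand{\sG}{\mathsf G}
\newcommand{\no}[1]{{:}#1{:}}\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Fil}{Fil}
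\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Iw}{Iw}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\tr}{tr}

\title{On the Iwahori-socle filtration of mod $p$ automorphic forms for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$, possibly ramified, and let $n\ge2$. Let $\pi$ be a representation of $\GL_n(K)$ given by a Hecke eigenspace of mod $p$ automorphic forms on a definite unitary group. Suppose that $p$ is large with respect to $n$ and the ramification index, and that the local Galois representation is a general successive extension of suitable generic characters. We compute the graded module attached to the pro-$p$ Iwahori socle filtration of $\pi$. It is a sum of quotients of the graded Iwasawa algebra by Gaudin Hamiltonians, and its Hilbert series is an explicit product. The Hamiltonians arise as the leading terms of the action of the Galois deformation ring.
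\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main results}

Let $p$ be a prime, $n\ge 2$, and $G$ a unitary group in $n$ variables over a totally real field, compact at infinity and isomorphic to $\GL_n$ at the $p$-adic places. Fix a $p$-adic place $\mathfrak v$ with completion $K$. An automorphic Galois representation $\ov r$ over a finite field $\F$ of characteristic $p$ cuts out an admissible smooth representation of $\GL_n(K)$,
\begin{equation}\label{eq:pi}
\pi:=\varinjlim_{U_{\mathfrak v}}S(U^{\mathfrak v}U_{\mathfrak v},\mathbb W)[\m_{\ov r}],
\end{equation}
inside the space of algebraic modular forms on $G$. Here $\mathbb W$ is a coefficient system at the other $p$-adic places. We work in the Taylor--Wiles setting of \S\ref{sec:global}. We write $\brho$ for $\ov r|_{G_K}\otimes\omega^{n-1}$, where $\omega$ is the mod $p$ cyclotomic character.

Let $I_1\subset I$ be the pro-$p$ Iwahori and Iwahori subgroups, and let $\m$ be the maximal ideal of $\Lambda:=\F[[I_1]]$. The socle filtration of $\pi|_{I}$ is dual to the $\m$-adic filtration of $\pi^\vee$.

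When $n=2$ and $K$ is unramified, the graded module $\gr_\m(\pi^\vee)$ is well understood in the parallel setting of Shimura curves. Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS1}, Hu and Wang \cite{HW} and Wang \cite{Wa} bounded it from above. It was then computed in \cite{BHHMS4}, and its Hilbert series was found in \cite{BHHMS5}. The theorems of \cite{BHHMS2,BHHMS4,BHHMS5} on irreducibility, length and subquotients all rest on this module. Dotto and Le Hung \cite{DL} extended the upper bound to division algebras. For $\GL_2$ over a ramified field, Sorgdrager \cite{So} and Zhao \cite{Zh} obtained the Gelfand--Kirillov dimension by a different method, and finite length was deduced in \cite{DLLM}. That method does not give the graded module. The introduction of \cite{DLLM} records that no generalization of \cite{BHHMS1} is known for ramified $K$ or for $\GL_n$.

In this paper we compute $\gr_\m(\pi^\vee)$ for all $n$ and arbitrary ramification, for $\brho$ in the class that we now describe. Let $e$ and $f$ be the ramification index and residue degree of $K$, let $d:=ef$, and let $J$ be the set of embeddings of the residue field into $\F$. We will construct a nonzero polynomial $P\in\Z[X_1,\dots,X_n]$ that depends only on $n$ and $e$. We call $\kappa=(\kappa_j)\in(\Z^n)^J$ \emph{generic} if for all $j$
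\[
0\le\kappa_{j,n}<p,\qquad \kappa_{j,1}>\dots>\kappa_{j,n}>\kappa_{j,1}-p,\qquad P(\kappa_j)\not\equiv0\pmod p .
\]
This forces $p$ to be large, and the last condition excludes a proportion $O(1/p)$ of the possible $\kappa_j$. We call $\brho$ \emph{Wronskian of exponent $\kappa$} if its \'etale $\varphi$-module (\S\ref{sec:wr}) has Frobenius matrices
\[
\Big(\big(v^{e+1}\tfrac{d}{dv}\big)^{k-1}\big(v^{\kappa_{j,i}}y_{j,i}\big)\Big)_{1\le k,i\le n}\qquad\text{with }y_{j,i}\in\F[[v]]^\times .
\]
Such a $\brho$ is a successive extension of characters whose restrictions to inertia are $\omega^{i-1}\prod_j\omega_j^{\kappa_{j,i}}$. Conversely, \emph{a Zariski-dense open set of these successive extensions is Wronskian} (Proposition \ref{prop:dense}). So our results concern the general points of a family of irreducible components of the Emerton--Gee stack \cite{EG}.

For the rest of the introduction, $\brho$ is Wronskian of generic exponent $\kappa$. Put $W:=S_n^J$. For $\nu\in(\Z^n)^J$, let $[\nu]$ be the corresponding character of $I/I_1$.

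\begin{thm}[Lemma \ref{lem:Omega} and Corollary \ref{cor:main}]\label{thm:A}
There is an integer $r\ge1$ such that $\pi^{I_1}\cong\bigoplus_{w\in W}[w\kappa]^{\oplus r}$, and
\[
\sum_{a\ge0}\dim_\F\big(\pi[\m^{a+1}]/\pi[\m^a]\big)\,T^a
= r\left(n!\;\frac{\prod_{k=1}^n\prod_{l=1}^{ke-1}(1-T^{nl})}{\prod_{a=1}^{ne-1}(1-T^a)^n}\right)^{f}.
\]
\end{thm}

At minimal level $r=1$. For $n=2$ and $e=1$ we then get $2^f(1+T)^f/(1-T)^f$, which is the formula of \cite[\S4]{BHHMS5} when $\brho$ has one Serre weight. For $\GL_3(\Q_p)$ we get
\[
\frac{6(1+T+T^2)^2(1+T^2+T^4)}{(1-T)(1-T^2)^2}=6(1+3T+9T^2+17T^3+\cdots).
\]

To describe the module itself, let $\hn\subset\gl_n(\F[t])$ consist of the matrices that are strictly upper triangular at $t=0$, and put $\fa:=\hn/t^e\hn$. For Lazard's filtration we have $\gr\Lambda\cong U(\fa)^{\otimes J}$. To a generic $\kappa_0\in\F^n$, the Gaudin model attaches an explicit set $\sG_{\kappa_0}\subset U(\fa)$ of $e\binom{n+1}2$ commuting homogeneous elements (\S\ref{sec:gaudin}).

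\begin{thm}[Theorem \ref{thm:main}]\label{thm:B}
There is an $I/I_1$-equivariant isomorphism of graded right $\gr\Lambda$-modules
\[
\gr_\m(\pi^\vee)\cong\bigoplus_{w\in W}\Big([w\kappa]\otimes\bigotimes_{j\in J}U(\fa)/\sG_{w_j\kappa_j}U(\fa)\Big)^{\oplus r}.
\]
In particular, up to the multiplicity $r$, this module depends only on $\brho$.
\end{thm}

For $n=2$ and $e=1$ each tensor factor is the ring $\F[y,z]/(yz)$ of \cite{BHHMS1}. In general it quantizes the zero fibre of a Hitchin map on $\mathbb P^1$, in the way that the Hecke eigensheaves of Beilinson and Drinfeld \cite{BD} do. Theorem \ref{thm:B} follows from a description of the action of the lifting ring $R^\square$ of $\brho$ on the patched module $M$.

\begin{thm}[Propositions \ref{prop:symbols} and \ref{prop:generate}]\label{thm:C}
Modulo the uniformizer, the locus of lifts of Hodge--Tate weights $\{0,\dots,n-1\}$ and tame type $[\kappa]$ is cut out in $R^\square$ by $d\binom{n+1}2$ explicit functions, which are part of a regular system of parameters. On a slice of $M$ transverse to this locus, the leading terms of their actions are the Gaudin Hamiltonians.
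\end{thm}

As by-products, $\pi^\vee$ has a Koszul resolution over $\Lambda$, it is Cohen--Macaulay of dimension $d\binom n2$, and we obtain all the groups $\Ext^i_I(\chi,\pi)$ for characters $\chi$ (Corollary \ref{cor:main}). We also find that the multiplicity one property behind \cite{BHHMS1,DL} has no direct analogue once $n\ge3$ or $e\ge2$ (Remark \ref{rem:mult}).

The results have two limitations. We do not make $P$ explicit. We also do not treat special points such as semisimple $\brho$, which \cite{BHHMS4,BHHMS5} do cover for unramified $\GL_2$. The proofs use only the assumptions of \S\ref{sec:abstract}, and these are checked for \eqref{eq:pi} in \S\ref{sec:global}.

\subsection{Sketch proof of Theorems \ref{thm:B} and \ref{thm:C}}

We do not compute presentations of deformation rings or of patched modules of lattices. The proof has three steps.
\begin{enumerate}
\item[(a)] Weierstrass preparation, applied to the first row of a universal Frobenius matrix, produces functions $q_{j,i,l}\in R^\square$. Each of them vanishes identically on many potentially crystalline deformation rings.
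\item[(b)] As a result, the leading term of the action of $q_{j,i,l}$ is an element of an enveloping algebra that kills many weight spaces. We show that such an element is determined by one commutation relation and by its eigenvalues on extremal weight vectors. The Hodge filtration imposes Wronskian conditions on these eigenvalues. By a theorem of Mukhin, Tarasov and Varchenko, the Gaudin algebra satisfies the same conditions. This identifies the leading terms.
\item[(c)] The Gaudin Hamiltonians generate their own centralizer in low degree, so the corresponding functions are coordinates on $R^\square$. Their classical symbols form a regular sequence, so a Koszul complex computes $\gr_\m(\pi^\vee)$.
\end{enumerate}

Several ideas come from elsewhere. Probing $\pi$ with locally algebraic representations of small weight is the method of \cite{BHHMS1}, and doing so directly on $I$ is due to \cite{DL}. The approximation of the monodromy operator in \S\ref{sec:functions} follows \cite{LLHLM}. The link between the Gaudin model and opers goes back to \cite{FFR}, and Feng and Le Hung \cite{FL} have related the Emerton--Gee stack to mirror symmetry for Hitchin-type spaces. Step (b) borrows from the vanishing characterization of Capelli elements \cite{Ok} and from the centralizer arguments of \cite{Ry}.

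\subsection{Notation and preliminaries}

Put $D:=ne$, $m:=d\binom{n+1}2$ and $\eta:=(n-1,\dots,1,0)$. The letter $c$ denotes positive constants that depend only on $n$ and $e$ and may change from line to line. We fix an integer $N$ that is large compared with all of them. The polynomial $P$ is symmetric and divisible by $N!\prod_{a\ne b}\prod_{|s|\le N}(X_a-X_b-s)$. It is multiplied by further factors finitely many times in \S\ref{sec:prelim}. Thus $p>N$, and for generic $\kappa$ the differences $\kappa_{j,a}-\kappa_{j,b}$ with $a\ne b$ are at distance more than $N$ from $p\Z$.

Let $k_K$ be the residue field of $K$. Choose a uniformizer $\varpi$ with $\varpi^e$ in the Witt vectors of $k_K$. Let $L:=K(\varpi^{1/(p^f-1)})$ and identify $\Gal(L/K)$ with $k_K^\times$ through its action on this root. Composing with $j\in J$ gives the character $\omega_j$. We write $j-1$ for the embedding $x\mapsto j(x)^p$.

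Our coefficient ring $\cO$ has maximal ideal $\p$, residue field $\F$ and valuation normalized by $\val(p)=e$. We enlarge $\cO$ freely. In particular it contains elements $\gamma_j$ with $\gamma_j^{ne}=j(\varpi^e)$, and all roots of these and of unity that we need. Put $\varpi_j:=\gamma_j^n$ and $E_j:=v^e-\varpi_j^e$. The embeddings $K\to\cO[1/p]$ are the pairs $\iota=(j,\zeta)$ with $\zeta^e=1$, where $\iota(\varpi)=\zeta\varpi_j$.

Let $H\cong I/I_1$ be the Teichm\"uller torus, and put $[\nu](\diag(x_i)):=\prod_{j,i}j(x_i)^{\nu_{j,i}}$. If $\prod_j j^{d_j}$ is trivial on $k_K^\times$, then $d_j=pn_{j-1}-n_j$ for integers $n_j$ with $|n_j|\le\max_{j'}|d_{j'}|/(p-1)$. This has two consequences.
\begin{align}
&\text{If $[\nu]=[\nu']$ and all entries are $\le cp$ in size, then $\nu-\nu'$ is within $c$ of $(p\Z^n)^J$.}\label{eq:digit1}\\
&\text{If $[w\kappa+\mu]=[w'\kappa+\mu']$ and the entries of $\mu,\mu'$ are $\le c$ in size, then $(w,\mu)=(w',\mu')$.}\label{eq:digit2}
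\end{align}

A tuple $\lambda=(\lambda_\iota)$ of partitions with at most $n$ parts is \emph{small} if $\sum_\iota|\lambda_\iota|\le nD$. Let $V_\lambda$ be the corresponding representation of $\prod_\iota\GL_n$, obtained from Schur functors. For $\mu\in(\Z^n)^J$, let $V_\lambda[\mu]$ be the sum of the weight spaces whose weights $(\mu_\iota)$ satisfy $\sum_\zeta\mu_{(j,\zeta)}=\mu_j$ for all $j$.

Permutations act by $(wx)_{w(i)}=x_i$. The symbol $\theta$ means $z\,d/dz$ or $v\,d/dv$, according to the variable. Duals of smooth representations are regarded as right modules.

\section{Preliminaries}\label{sec:prelim}

This section contains the Lie theory that we need. Until \S\ref{sec:iwasawa} we work over a field $\Bbbk$ that contains the $e$-th roots of unity, and $\kappa\in\Bbbk^n$ is a single parameter with $P(\kappa)\ne0$.

\subsection{Some enveloping algebras}

The space $\hn$ has a basis $\sE_{ab}$ indexed by pairs of integers $a<b$ modulo $(n,n)\Z$. For $1\le a,b\le n$ we have $\sE_{a,b+nl}=t^le_{ab}$. We say that $\sE_{ab}$ has \emph{order} $(b-a)/n$. The $\sE_{ab}$ of order at most $e$ form a basis both of $\fa$ and of
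\[
\fg:=\hn/(t^e-1)\hn\cong\bigoplus_{\zeta^e=1}\gl_n .
\]
So $U:=U(\fg)$ has an increasing filtration $U_{\le\tau}$ by order, with associated graded ring $U(\fa)$. Weights are taken with respect to the elements $\sh_i:=\sE_{i,i+ne}$, and a superscript $0$ denotes the part of weight zero. We use the same notation for $\bU:=U^{\otimes J}$.

Since $\fg$ is an associative algebra, there is a \emph{normal ordering} bijection $\Sym(\fg)\to U$, defined recursively by
\[
X\cdot\no{X_1\cdots X_k}=\no{XX_1\cdots X_k}+\sum_s\no{X_1\cdots(XX_s)\cdots X_k}.
\]
It respects weights and the order filtration, and $\no{X_1\cdots X_k}$ has PBW symbol $X_1\cdots X_k$. On a tensor power of the standard module, $\no{X_1\cdots X_k}$ acts by applying the $X_s$ to distinct tensor factors in all possible ways. Equivalently, its matrix coefficients are obtained by differentiating those of the group at $g=1$, with $e_{ab}$ acting as $\partial/\partial g_{ab}$.

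For $i\in S\subset\{1,\dots,n\}$, let $i=a_0<\dots<a_k=i+n$ be the integers of $[i,i+n]$ that are congruent modulo $n$ to an element of $S$. Put $\mathsf p_S:=\sE_{a_0a_1}\cdots\sE_{a_{k-1}a_k}\in\Sym(\fg)$. Let $\mathcal S_{i,l}\subset U^0_{\le l}$ be the span of the elements $\no{\mathsf p_{S_1}\cdots\mathsf p_{S_l}}$ in which every $S_s$ contains $i$.

\begin{lem}\label{lem:vanish}
\begin{enumerate}
\item[(i)] An element of $\bU_{\le D}$ that kills every small $V_\lambda$ is zero.
\item[(ii)] Let $\tau\le l\le D$, with $l$ a positive integer, and let $0\ne x\in\bU^0_{\le\tau}$. Suppose that $x$ kills $V_\lambda[\mu]$ whenever $\lambda$ is small and $\mu_{j,i}<l$. Then $\tau=l$, and $x$ lies in the subspace $\mathcal S_{i,l}$ of the $j$-th tensor factor.
\end{enumerate}
\end{lem}

\begin{proof}
Grade $\Sym(\fg^J)$ by $\nu\in(\Z_{\ge0}^n)^J$, where $\nu_{j,i}$ counts the factors $\sE_{ab}$ from the $j$-th copy with $b\equiv i\pmod n$. Write $x=\sum\no{x_\nu}$. Only $\nu$ with $|\nu|\le nD$ occur. Let $\mathbb V:=\bigoplus_\iota\Bbbk^n$, so that $\mathbb V^{\otimes|\nu|}$ is a sum of small $V_\lambda$. On its weight $\nu$ subspace, $\no{x_{\nu'}}$ acts by zero unless $\nu'\le\nu$ entrywise. The element $\no{x_\nu}$ acts there as the corresponding symmetric tensor, which is nonzero if $x_\nu\ne0$.

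Taking $\nu$ minimal with $x_\nu\neq0$ proves (i). In (ii) it shows that every monomial of $x$ has $\nu_{j,i}\ge l$. A monomial of weight zero is a union of closed walks on copies of $\Z/n\Z$, and its order is their total winding number. Each visit to $i$ costs at least one full turn. So the order is at least $l$, with equality only for the products $\mathsf p_{S_1}\cdots\mathsf p_{S_l}$.
\end{proof}

\subsection{Gaudin Hamiltonians}\label{sec:gaudin}

Consider the row determinant
\[
z^n\operatorname{rdet}\Big(\delta_{ab}\frac{d}{dz}-\sum_{l\ge0}(t^le_{ba})\,z^{-l-1}\Big).
\]
By Talalaev's theorem, its coefficients in $U(\gl_n[t])$ commute with each other and with $\gl_n$ (\cite{Ta}, see \cite[\S2]{MTV2}). Let $\mathfrak b^-\supset\mathfrak n^-$ be the lower triangular subalgebras of $\gl_n$. Project to $\Bbbk_{\kappa-\eta}\otimes_{U(\mathfrak b^-)}U(\gl_n[t])\cong U(\hn)$. This projection is multiplicative on $\gl_n$-invariant elements. We obtain an operator $\sum_{l\ge0}z^{-l}\mathcal P_l(\theta)$, where
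\[
\mathcal P_0(\theta)=\prod_i(\theta-\kappa_i),\qquad \mathcal P_l(\theta)=\sum_{k=1}^n\sfb_{k,l}\,\theta^{n-k}\quad(l\ge1).
\]
The formula for $\mathcal P_0$ is the eigenvalue of the Capelli determinant. The $\sfb_{k,l}\in U(\hn)$ commute, have weight zero, are homogeneous of order $l$, and have PBW degree at most $k$. We put
\[
\sG_\kappa:=\{\sfb_{k,l}:1\le k\le n,\ 1\le l<ke\}\cup\{\sh_1,\dots,\sh_n\},
\]
and use the same names for the images in $U$ and in $U(\fa)$.

Define $\sq_{i,l}$ for $l\le D$ by $\sq_{i,0}=1$ and
\begin{equation}\label{eq:rec}
\sum_{s=0}^l\mathcal P_{l-s}(\kappa_i-s)\,\sq_{i,s}=0 .
\end{equation}
These are the first coefficients of the formal solution $z^{\kappa_i}\sum_l\sq_{i,l}z^{-l}$. Conversely, \eqref{eq:rec} and Lagrange interpolation give
\begin{equation}\label{eq:beta}
\sfb_{k,l}=\beta_{k,l}\big(\kappa;(\sq_{i,s})_{i,s}\big).
\end{equation}
Here $\beta_{k,l}$ is a polynomial of weighted degree $l$ in the $\sq_{i,s}$, with only the differences $\kappa_a-\kappa_b$ in its denominators. It is invariant under simultaneous permutation of the indices $i$ in $\kappa$ and $\sq$.

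Let $\lambda$ be one partition with at most $n$ parts and $\lambda_1\le D$, and let $\mu$ be a permutation of $\lambda$. We place $\lambda$ at $\zeta=1$ and call the line $V_\lambda[\mu]$ a \emph{test line}. Let $A$ be a commutative $\Bbbk$-algebra. A tuple of polynomials $Q_i\in1+z^{-1}A[z^{-1}]$ with $\deg_{z^{-1}}Q_i\le\mu_i$ has \emph{type} $(\lambda,\mu)$ if, for every $B\subset\{1,\dots,n\}$,
\[
\mathcal W_B:=\det\big((\theta+\kappa_i)^kQ_i\big)_{i\in B,\ 0\le k<|B|}\quad\text{is divisible by }(1-z^{-1})^{\lambda_n+\dots+\lambda_{n-|B|+1}}.
\]

\begin{lem}\label{lem:type}
There is at most one tuple of type $(\lambda,\mu)$.
\end{lem}

\begin{proof}
Order the indices so that $\mu_{i_1}\le\dots\le\mu_{i_n}$, and let $B=\{i_1,\dots,i_k\}$. The degree of $\mathcal W_B$ is at most the exponent in the definition, and its constant term is a Vandermonde determinant. So $\mathcal W_B$ is determined. Suppose that two tuples agree at $i_1,\dots,i_{k-1}$, and that at $i_k$ they first differ in the coefficient of $z^{-s}$. Then the coefficients of $z^{-s}$ in the two $\mathcal W_B$ differ, because the Vandermonde determinant of $\kappa_{i_1},\dots,\kappa_{i_{k-1}},\kappa_{i_k}-s$ is nonzero. This is a contradiction.
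\end{proof}

\begin{prop}\label{prop:MTV}
\begin{enumerate}
\item[(i)] The element $\sq_{i,l}$ kills $V_\lambda[\mu]$ if $\lambda$ is small and $\mu_i<l$. Hence $\sq_{i,l}\in\mathcal S_{i,l}$.
\item[(ii)] On a test line $V_\lambda[\mu]$, the eigenvalues of $\sum_l\sq_{i,l}z^{-l}$ form a tuple of type $(\lambda,\mu)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the following theorem of Mukhin, Tarasov and Varchenko (\cite{MTV1}, \cite[\S6]{MTV2}). Take a tensor product of irreducible polynomial $\gl_n$-modules of highest weights $\lambda^{(s)}$, evaluated at distinct real points $z_s$. On its singular vectors of weight $\xi$, the coefficients of Talalaev's operator are simultaneously diagonalizable. For each eigenvector, the kernel of the resulting scalar operator is an $n$-dimensional space of polynomials. The degrees occurring in it are the entries of $\xi+\eta$, and the orders of vanishing at $z_s$ are the entries of $\lambda^{(s)}+\eta$.

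Replace the evaluation points $\zeta$ by variables. Both assertions become polynomial identities over $\Z[1/N!]$ after clearing denominators. So we may assume that $\Bbbk=\mathbb C$, that the points are real, distinct and nonzero, and that $\kappa$ is integral with $\kappa_n$ and all $\kappa_i-\kappa_{i+1}$ very large. In (ii) the only relevant point is $1$.

Add a factor of highest weight $\kappa-\eta-\mu$ at the point $0$, with highest weight vector $v_+$. Then $v_+\otimes V_\lambda[\mu]$ maps isomorphically onto the weight $\kappa-\eta$ part of the $\mathfrak n^-$-coinvariants. That part is isomorphic to the space of singular vectors of weight $\kappa-\eta$. Since $\hn$ kills $v_+$, Talalaev's operator acts on it as $\sum z^{-l}\mathcal P_l(\theta)$ acts on $V_\lambda[\mu]$.

For each eigenvector the kernel therefore has degrees $\kappa_i$, and orders $\kappa_i-\mu_i$ at $0$. So it has a basis $z^{\kappa_i}Q_i$ with $Q_i\in1+z^{-1}\mathbb C[z^{-1}]$ of degree at most $\mu_i$. By \eqref{eq:rec} the coefficients of $Q_i$ are the eigenvalues of the $\sq_{i,l}$. With Lemma \ref{lem:vanish} this gives (i). In a space of functions with orders of vanishing $\lambda+\eta$ at $1$, the Wronskian of any $k$ elements vanishes there to order at least $\lambda_n+\dots+\lambda_{n-k+1}$. This gives (ii).
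\end{proof}

We can now compute $\sq_{i,1}$. Let $e_S$, with $i\in S$, be a standard basis vector of $\bigwedge^{|S|}\Bbbk^n$. The condition on $\mathcal W_{S^c\cup\{i\}}$ shows that $\sq_{i,1}$ acts on $e_S$ by $-\prod_{a\notin S}(\kappa_i-\kappa_a)/(\kappa_i-\kappa_a-1)$. The element $\no{\mathsf p_{S'}}$ acts on $e_S$ by $(-1)^{|S'|-1}$ if $S'\subset S$, and by zero otherwise. Hence an element of $\mathcal S_{i,1}$ is determined by these eigenvalues, and $\sq_{i,1}$ is a nonzero multiple of
\begin{equation}\label{eq:q1}
\sum_{S\ni i}\Big(\prod_{a\in S\setminus\{i\}}\xi_a\Big)\no{\mathsf p_S},\qquad \xi_a:=(\kappa_i-\kappa_a)^{-1}.
\end{equation}

\begin{prop}\label{prop:unique}
For a suitable $P$ the following holds. Let $l\le D$, and let $x\in\mathcal S_{i,l}$ kill all test lines. If $l\ge2$, assume also that $x$ commutes with $\sq_{i,1}$. Then $x=0$.
\end{prop}

\begin{proof}
We have just seen the case $l=1$. For $l\ge2$ we must show that a certain linear map is injective. By \eqref{eq:q1} its matrix is polynomial in $\xi$. It is enough to prove injectivity in characteristic zero for generic $\xi$, since we can then put the norm of the numerator of a nonzero maximal minor into $P$. We set all the $\xi_a$ equal and let them tend to zero. It suffices to prove injectivity in the limit.

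For $i<a<i+n$ write $w_a:=\sE_{ia}$ and $u_a:=\sE_{a,i+n}$, and put $h:=\sE_{i,i+n}$. The PBW symbol $\ov x$ of $x$ is a polynomial in $h$, the $u_a$, the $w_a$, and the $\sE_{ab}$ with $i<a<b<i+n$.

\emph{Case $e\ge2$.} In the limit $x$ commutes with $h$. For the Poisson bracket we have $\{h,w_a\}=\sE_{i,a+n}$ and $\{h,u_a\}=-\sE_{a,i+2n}$, and $h$ commutes with the other variables. These brackets are, up to sign, distinct basis vectors of $\fg$ that do not occur in $\ov x$. So $\ov x$ involves no $u_a$ or $w_a$, and it is a multiple of $h^l$. All other monomials spanning $\mathcal S_{i,l}$ have larger degree, so $x$ is a multiple of $\no{h^l}$. This element acts by $l!$ on $e_i^l\in\Sym^l\Bbbk^n$. Hence $x=0$.

\emph{Case $e=1$.} Now $h=\sh_i$ commutes with $x$. Removing this term from \eqref{eq:q1} and dividing by $\xi$, we find that in the limit $x$ commutes with $\no{C}$, where $C:=\sum_au_aw_a$.

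Let $\mathsf A=(e_{ab})_{a,b\ne i}$, with the indices ordered as $i+1,\dots,i+n-1$. Since $\tr\mathsf A^2+2C+h^2$ is invariant, $\ov x$ Poisson commutes with $\tr\mathsf A^2$. This says that $\sum_{a,b}e_{ba}\,\mathfrak d_{ab}\ov x=0$, where $\mathfrak d_{ab}$ is the action of $e_{ab}\in\gl_{n-1}$ on the variables $u,w$ only. No $\mathfrak d_{ab}\ov x$ involves an entry of $\mathsf A$ on or below the diagonal. Hence $\mathfrak d_{ab}\ov x=0$ for $a\le b$. A vector killed by a Borel subalgebra is invariant, so $\ov x$ depends on $u,w$ only through $C$. As $\ov x$ has weight zero, it is a combination of the $C^sh^{l-s}$.

Each $\no{C^sh^{l-s}}$ lies in $\mathcal S_{i,l}$. It is $\gl_{n-1}\times\gl_1$-invariant, so it commutes with $\no C$. By induction on the PBW degree, $x$ is a combination of these $l+1$ elements.

Fix $a\ne i$ and $0\le b\le l$. The test line of weight $le_i+be_a$ in $V_{(l,b)}$ has matrix coefficient $g_{ii}^{l-b}(g_{ii}g_{aa}-g_{ia}g_{ai})^b$. So $\no{C^sh^{l-s}}$ acts on it by zero if $s>b$, and by $(-1)^b(b!)^2(l-b)!$ if $s=b$. This system is triangular, and hence $x=0$.
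\end{proof}

\subsection{The Hitchin map}

\begin{prop}\label{prop:hitchin}
For a suitable $P$ the following hold.
\begin{enumerate}
\item[(i)] The PBW symbols of the elements of $\sG_\kappa$ form a regular sequence in $\Sym(\fa)$.
\item[(ii)] Let $\tau\le D$, and choose a parameter $\kappa_j$ with $P(\kappa_j)\ne0$ for each $j$. An element of $\bU_{\le\tau}$ that commutes with $\sG_{\kappa_j}$ in the $j$-th factor, for all $j$, is a polynomial in these elements of weighted degree at most $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over $\mathbb C$. Both $\Sym(\fa)$ and $\Sym(\fg)$ are the ring of functions on the following space $\mathcal X$ of dimension $en^2$. Its points are the polynomial matrices $X(x)$ of degree at most $e$ such that $X(0)$ is strictly upper triangular and the coefficient $X_\infty$ of $x^e$ is lower triangular. The $\sh_i$ are the diagonal entries of $X_\infty$.

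Write $\det(y-X(x))=y^n+\sum\mathsf c_{k,l}x^ly^{n-k}$. Then $\mathsf c_{k,0}=0$, and $\mathsf c_{k,ke}$ is a polynomial in the $\sh_i$. The degree $k$ symbol of $\sfb_{k,l}$ in $\Sym(\fa)$ is $\mathsf c_{k,l}$. In $\Sym(\fg)$ it is the coefficient of $x^l$ in $(1-x^e)^{-k}\sum_{l'}\mathsf c_{k,l'}x^{l'}$. In both cases the symbols of $\sG_\kappa$ generate the algebra
\[
\mathcal H:=\mathbb C[\mathsf c_{k,l}\ (1\le l<ke),\ \sh_i].
\]

\textbf{Step 1.} The common zero locus of the generators is the set $\mathcal N$ of nilpotent $X$. We show that $\dim\mathcal N\le e\binom n2$, which gives (i) over $\mathbb C$. The argument is Ginzburg's \cite{Gi}.

Let $\mathrm{Fl}$ be the flag variety. For $X\in\mathcal N$ there is a morphism $F:\mathbb P^1\to\mathrm{Fl}$ such that $X(x)$ lies in the nilradical of $F(x)$ for all $x$. The pairs $(X,F)$ form a countable union of smooth varieties, on each of which $F(0)$ stays in one orbit of the upper Borel subgroup and $F(\infty)$ in one orbit of the lower one. Map such a variety to $T^*\mathrm{Fl}^e$ by taking the flags $F(\zeta)$ and the residues at $\zeta$ of $X\,dx/(x(x^e-1))$.

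For a tangent vector $\delta F$, the form $\langle X,\delta F\rangle\,dx/(x(x^e-1))$ has residue zero at $0$ and at $\infty$, since $X(0)$ and $X_\infty$ are conormal to the two orbits. By the residue theorem the Liouville form pulls back to zero. So the image is isotropic and has dimension at most $e\binom n2$. The values $X(\zeta)$ determine $X\in\mathcal X$, and the bound follows. In particular $\Sym(\fg)$ is free over the polynomial ring $\mathcal H$.

\textbf{Step 2.} We show that a general fibre of $\mathcal X\to\operatorname{Spec}\mathcal H$ is irreducible. A general spectral curve is smooth: this follows from Bertini's theorem away from $x=y=0$, and from $\mathsf c_{n,1}\ne0$ at that point. Consider all polynomial matrices of degree at most $e$ with this spectral curve. By \cite[Th\'eor\`eme 1.4]{Be} they form a $\mathrm{PGL}_n$-bundle over an open subset of the Jacobian, so they form an irreducible variety.

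Each such matrix is regular nilpotent at $0$, and so determines a flag. An ordering of the eigenvalues of its leading coefficient determines a second flag. The open set where the two flags are opposite is $\GL_n\times^{\mathbb T}(\text{our fibre})$, where $\mathbb T$ is the diagonal torus. As $\mathbb T$ is connected, the fibre is irreducible.

\textbf{Step 3.} A Poisson commutative subalgebra of $\Sym(\gl_n^e)$ has transcendence degree at most $e(n^2+n)/2$, and $\mathcal H$ attains this bound. So if $x\in U$ commutes with $\sG_\kappa$, its symbol is algebraic over $\mathcal H$. By Step 2 the symbol lies in the fraction field of $\mathcal H$, and by freeness it lies in $\mathcal H$. By induction on the PBW degree, $x$ is a polynomial in $\sG_\kappa$. By (i) the elements of $\sG_\kappa$ are algebraically independent in $U(\fa)$. So the order of such a polynomial equals its weighted degree.

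\textbf{Step 4.} Assertion (i) persists modulo all but finitely many primes. For one tensor factor, (ii) then says that a finite matrix depending polynomially on $\kappa$ has its generic rank. This holds when $P(\kappa)\ne0$, after enlarging $P$. Finally $\bU_{\le D}\subset\bigotimes_jU_{\le D}$, and the centralizer in the latter space is the tensor product of the centralizers. The bound on the weighted degree follows from (i) as before.
\end{proof}

\subsection{Symbols in the Iwasawa algebra}\label{sec:iwasawa}

From now on $\Bbbk=\F$ and $\kappa\in(\Z^n)^J$ is generic. Let $\mathfrak P$ be the radical of the Iwahori order, so that $I_1=1+\mathfrak P$. Give $1+X$ the weight $a/n$ if $X\in\mathfrak P^a\setminus\mathfrak P^{a+1}$. As $p>ne+1$, this is $e$ times a $p$-valuation. Together with $\val$ it defines Lazard's filtration $\Fil^\tau$ on $\Lambda_\cO:=\cO[[I_1]]$, and hence a filtration on $\Lambda$.

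Put $\delta_j:=\diag(\gamma_j^{-1},\dots,\gamma_j^{-n})$. We let $I$ act on the $\cO$-module $V_\lambda$ through
\[
g\longmapsto(\delta_j\,\iota(g)\,\delta_j^{-1})_{\iota=(j,\zeta)}\in\prod_\iota\GL_n(\cO).
\]
Then $I_1$ acts trivially on $V_\lambda/\p$. For $g=1+X$ of weight $\tau$ and $\gamma\in\cO$ of valuation $\tau$, put
\[
[(g-1)/\gamma]:=\big(\gamma^{-1}\delta_j\iota(X)\delta_j^{-1}\bmod\p\big)_\iota\in\fg^J .
\]
Lazard's theorem says that $\gr\Lambda_\cO$ is the enveloping algebra of $\gr I_1$ with scalars extended to $\gr\cO$ \cite[Theorem 28.3]{Sch}. Moreover, $\delta_j\iota(\sE_{ab}(\varpi))\delta_j^{-1}=\gamma_j^{b-a}\sE_{ab}(\zeta)$. It follows that the rule above extends to $H$-equivariant bijections
\[
\Fil^\tau\Lambda_\cO/\Fil^{>\tau}\Lambda_\cO\xrightarrow{\ \sim\ }\bU_{\le\tau},\qquad x\mapsto[x/\gamma]\quad(\val\gamma=\tau),
\]
which are compatible with products. We call $[x/\gamma]$ a \emph{symbol}. It has two properties.
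\begin{enumerate}
\item[(S1)] The operator $x/\gamma$ preserves $V_\lambda$ and acts on $V_\lambda/\p$ by $[x/\gamma]$.
\item[(S2)] Fix $\gamma_0$ of valuation $1/n$. Sending $x\in\Fil^{a/n}$ to the order $a/n$ part of $[x/\gamma_0^a]$ induces an isomorphism $\gr\Lambda\cong U(\fa)^{\otimes J}$.
\end{enumerate}
In graded modules, order $a/n$ corresponds to degree $a$.

\section{On the deformations of Wronskian representations}

We construct functions on $R^\square$ that will act with symbols $\sq_{i,l}$ and $\sh_i$.

\subsection{Wronskian representations}\label{sec:wr}

Let $G_\infty$ be the absolute Galois group of $K(\varpi^{1/p^\infty})$. Fontaine's contravariant equivalence attaches an \'etale $\varphi$-module $\bigoplus_j\mathcal M_j$ to a representation of $G_\infty$ over an artinian $\cO$-algebra $A$. Each $\mathcal M_j$ is free over $A((v))$, we have $\varphi(v)=v^p$, and $\varphi$ maps $\mathcal M_{j-1}$ to $\mathcal M_j$. A change of basis replaces the Frobenius matrices $\Phi_j$ by $g_j^{-1}\Phi_j\varphi(g_{j-1})$. Let $\Iw(A)\supset\Iw_1(A)$ be the subgroups of $\GL_n(A[[v]])$ of matrices that are upper triangular, respectively upper unipotent, modulo $v$. In this section $\hn$ means $\Lie\Iw_1$.

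For a row vector $y$ put $\nabla_jy:=\theta y+y\diag(\kappa_j)$. Let $\Wr_j(y)$ be the matrix with rows $(v^e\nabla_j)^{k-1}y$ for $1\le k\le n$. We assume from now on that $\brho$ is Wronskian of exponent $\kappa$, and we fix a basis in which
\[
\ov\Phi_j=\ov B_jv^{\kappa_j},\qquad\ov B_j=\Wr_j(y_j),\qquad y_j\in(\F[[v]]^\times)^n .
\]
By the Vandermonde determinant,
\begin{equation}\label{eq:smith}
\ov B_j=\diag(1,v^e,\dots,v^{(n-1)e})\,G_j,
\end{equation}
where $G_j\in\GL_n(\F[[v]])$ has unit leading principal minors. The matrix $\ov X_j:=v^e(\theta\ov\Phi_j)\ov\Phi_j^{-1}$ is a companion matrix whose last row is divisible by $v^e$. In particular $\ov X_j\in\hn$.

Put $\alpha_j:=-\kappa_{j+1}/p$ and $\|Y\|_j:=\ord_v(v^{-\alpha_j}Yv^{\alpha_j})$. For a matrix $Y$ over $\F((v))$, genericity gives
\[
Y\in\Lie\Iw\iff\|Y\|_j>-N/p,\qquad Y\in\hn\iff\|Y\|_j\ge N/p .
\]
Since $v^{\kappa_j}\varphi(Y)v^{-\kappa_j}=\varphi(v^{-\alpha_{j-1}}Yv^{\alpha_{j-1}})$, we have the basic estimate
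\begin{equation}\label{eq:contract}
\Big|\,\|\ov\Phi_j\varphi(Y)\ov\Phi_j^{-1}\|_j-p\|Y\|_{j-1}\Big|\le c .
\end{equation}
Given $l_j\in\Iw_1(\F)$, we can therefore solve $g_j=\ov\Phi_j\varphi(g_{j-1})\ov\Phi_j^{-1}l_j^{-1}$ in $\Iw_1(\F)$ by iteration. So multiplying the Frobenius matrices on the left by $\Iw_1(\F)$ does not change the $\varphi$-module up to isomorphism.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(i)] We have $\brho^{\rm ss}|_{I_K}\cong\bigoplus_i\prod_j\omega_j^{\kappa_{j,i}+e(i-1)}$. The lifting ring $R^\square$ is formally smooth over $\cO$ of relative dimension $n^2+dn^2$.
\item[(ii)] Let $V$ be a finite $\F[G_K]$-module of which $\omega$ is not a constituent, for example $\ad\brho$. A cocycle $G_K\to V$ that vanishes on $G_\infty$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply the Gauss decomposition to $G_j$ in \eqref{eq:smith}. It shows that $\Iw_1(\F)\ov B_j$ contains an upper triangular matrix whose $i$-th row is divisible by $v^{e(i-1)}$ and has diagonal entry in $\F^\times v^{e(i-1)}$. This determines $\brho^{\rm ss}$, because $G_\infty$ surjects onto the tame quotient of $G_K$. By genericity, $\omega$ is not a constituent of $\ad\brho$. Hence $H^2(G_K,\ad\brho)=0$.

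(ii) The cocycle defines an equivariant map to $V$ from the augmentation submodule of the permutation module on the $p^s$-th roots of $\varpi$, for some $s$. The group $G_{K(\mu_{p^s})}$ permutes these roots transitively by translations. So the submodule is uniserial with cosocle $\omega$, and the map is zero.
\end{proof}

\subsection{Bases for potentially crystalline lifts}

Let $\psi=(\psi_i)$ be a character of $H$. A lift $\rho$ over a finite extension $\cO'$ of $\cO$ has \emph{type} $(\lambda,\psi)$ if it is semistable over $L$, with Hodge--Tate weights $\lambda_\iota+\eta$ and inertial type $\bigoplus\psi_i$. The cyclotomic character has weight $1$. By \cite{Ki2} these lifts are the points of a reduced $\cO$-flat quotient $R^{\lambda,\psi}$ of $R^\square$. If nonzero, it is equidimensional of relative dimension $n^2+d\binom n2$.

We recall the following from \cite[\S\S1.2, 1.3, 2.1]{Ki1} and \cite{Ki2}, for small $\lambda$. Put $u:=v^{1/(p^f-1)}$. After adjoining $u$, the $\varphi$-module of $\rho$ contains the Breuil--Kisin module $\mathfrak M=\bigoplus\mathfrak M_j$. This is a free $\cO'[[u]]$-lattice, stable under $\varphi$ and $\Gal(L/K)$. Its Frobenius matrices $C_j$ are such that $E_j^cC_j^{-1}$ is integral, and $(\mathfrak M/u)[1/p]$ is the contravariant Fontaine module of $\rho|_{G_L}$ with its descent data.

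Suppose that $\rho|_{G_L}$ is crystalline. Let $\Xi_j$ be the matrix of the $\varphi$-equivariant section of $\mathfrak M\to\mathfrak M/u$ over the open unit disc, so that
\[
\Xi_j(0)=1,\qquad \Xi_jC_j(0)=C_j\varphi(\Xi_{j-1}).
\]
At a point $u_0$ above $v=\iota(\varpi)$, the lattice $\mathfrak M$ is the modification of the constant bundle along the Hodge filtration. In other words,
\begin{equation}\label{eq:hodge}
\Xi_j\in\GL_n\big(\ov\Q_p[[u-u_0]]\big)\,(u-u_0)^{\lambda_\iota+\eta}\,\GL_n(\ov\Q_p).
\end{equation}
In particular $\det C_j$ is a unit times $\prod_\zeta(v-\zeta\varpi_j)^{|\lambda_{(j,\zeta)}+\eta|}$.

\begin{lem}\label{lem:point}
Let $\rho$ be a lift of type $(\lambda,\psi)$ with $\lambda$ small. Then $\rho$ is potentially crystalline, and $\psi=[w(\kappa-\mu)]$ for unique $w\in W$ and $\mu\in(\Z_{\ge0}^n)^J$ with $|\mu_j|=\sum_\zeta|\lambda_{(j,\zeta)}|$. Define $a_j\in\Q^n$ by
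\begin{equation}\label{eq:a}
w_{j+1}a_j=w_j(pa_{j-1}+\kappa_j-\mu_j).
\end{equation}
Then $|a_j-\alpha_j|\le c/p$. The fixed basis lifts to a basis $(m_{j,i})$ of the $\varphi$-module of $\rho$ such that $(v^{a_{j,i}}m_{j,i})$ is a basis of $\mathfrak M$. In the basis $(m_{j,i})$, the $i$-th column of $\Phi_j$ is divisible by $v^{\kappa_{j,i}-\mu_{j,i}}$.
\end{lem}

\begin{proof}
An eigenbasis of $\mathfrak M$ for $\Gal(L/K)$ has the form $v^{a_{j,i}}m_{j,i}$, with $a_{j,i}\in\frac1{p^f-1}\Z$ and $(m_{j,i})$ a basis of the $\varphi$-module. Then $C_j=v^{-a_j}\Phi_jv^{pa_{j-1}}$. Let $g_j$ express the reduction of $(m_{j,i})$ in the fixed basis, and put $g'_j:=v^{-\alpha_j}g_jv^{a_j}$. We have
\[
\varphi(g'_{j-1})=\ov B_j^{-1}v^{\alpha_j}\,g'_j\,\ov C_j .
\]
The outer factors and their inverses have order at least $-c$. Hence all the $g'_j$ and their inverses have order at least $-c/p$.

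Since $\sum_b(g'_j)_{ib}(g_j'^{-1})_{bi}=1$, each row of $g'_j$ has an entry whose order is within $c/p$ of zero. So each $\alpha_{j,i}$ is within $c/p$ of some $a_{j,b}$ modulo $\Z$. The $\alpha_{j,i}$ are $N/p$-separated modulo $\Z$. After permuting the $m_{j,i}$ and multiplying them by powers of $v$, we thus have $|a_j-\alpha_j|\le c/p$. Then $\|g_j^{\pm1}\|_j\ge-c/p$, so $g_j\in\Iw$. As $v^{-a_j}\Iw(\cO')v^{a_j}\subset\GL_n(\cO'[[u]])$, we can change basis so that $g_j=1$.

The $a_{j,i}$ are distinct modulo $\Z$. So the inertial type has distinct characters, and the monodromy operator vanishes. Since $C_j(0)$ is invertible over $\cO'[1/p]$, there are permutations $\sigma_j$ such that $\nu_j:=\sigma_j^{-1}a_j-pa_{j-1}$ is integral. The cyclic product of the $\sigma_j$ is trivial, because $p^fa_j\equiv a_j\pmod{\Z^n}$. So we can write $\sigma_j=w_{j+1}^{-1}w_j$. The descent data on $\mathfrak M/u$ are then those of the diagonal $\varphi$-module with matrices $v^{w_j\nu_j}$. After multiplying all $w_j$ on the left by one permutation, we get $\psi=[w\nu]$.

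The $i$-th column of $\Phi_j$ has order at least $a_{j,1}-pa_{j-1,i}>\nu_{j,i}-1$, so it is divisible by $v^{\nu_{j,i}}$. The reduction of its first entry has order exactly $\kappa_{j,i}$. Hence $\mu:=\kappa-\nu$ has non-negative entries. Comparing the order of $\det\ov\Phi_j$ with \eqref{eq:smith} gives $|\mu_j|$. Uniqueness follows from \eqref{eq:digit2}.
\end{proof}

Call a basis of the $\varphi$-module of a lift \emph{good} if it lifts the fixed basis and each $B_j:=\Phi_jv^{-\kappa_j}$ has a pole of order at most $nD$. The bases of Lemma \ref{lem:point} are good.

\begin{lem}\label{lem:good}
Any two good bases of a lift differ by elements of $\Iw$. The lifts that admit a good basis are represented by a quotient $R^{\rm g}$ of $R^\square$, and the universal lift over $R^{\rm g}$ has a good basis. For small $\lambda$, the ring $R^{\lambda,\psi}$ is a quotient of $R^{\rm g}$.
\end{lem}

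\begin{proof}
A change of basis by elements of $\Iw$ that lift $1$ preserves goodness. By induction on the length of the coefficient ring, the first assertion reduces to a change of basis $1+\epsilon Y_j$ with $\epsilon$ killed by the maximal ideal. Then $\|\ov\Phi_j\varphi(Y_{j-1})\ov\Phi_j^{-1}-Y_j\|_j\ge-c$. By \eqref{eq:contract} we get $\|Y_j\|_j\ge-c/p$, so $Y_j\in\Lie\Iw$.

Elements of $\Iw$ lift along surjections. So good bases can be glued over $A_1\times_{A_0}A_2$ when $A_2\to A_0$ is surjective, and they can be chosen compatibly in inverse limits. By Schlessinger's criterion the subfunctor is pro-representable. Being a subfunctor, it is represented by a quotient of $R^\square$. Finally, a basis as in Lemma \ref{lem:point} is defined over the preimage of $\F$ in $\cO'$. So every point of the reduced flat ring $R^{\lambda,\psi}$ factors through $R^{\rm g}$.
\end{proof}

\subsection{Some functions on the deformation space}\label{sec:functions}

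Fix a good basis over $R^{\rm g}$. Weierstrass preparation gives unique factorizations
\begin{equation}\label{eq:weier}
(\Phi_j)_{1i}=v^{\kappa_{j,i}}\Big(1+\sum_{l\ge1}q_{j,i,l}\,v^{-l}\Big)\cdot(\text{unit of }R^{\rm g}[[v]]).
\end{equation}
Put $X_j:=E_j(\theta\Phi_j)\Phi_j^{-1}$, a matrix over the completion of $R^{\rm g}((v))$ at the maximal ideal of $R^{\rm g}$. Let $h_{j,i}$ be the constant coefficient of $(X_j)_{ii}$. The $q_{j,i,l}$ and $h_{j,i}$ lie in the maximal ideal. We lift them arbitrarily to $R^\square$.

\begin{prop}\label{prop:galois}
Let $\lambda$ be small and suppose that $\mathsf R:=R^{\lambda,\psi}$ is nonzero. Let $w$, $\mu$ and $a_j$ be as in Lemma \ref{lem:point}.
\begin{enumerate}
\item[(i)] In $\mathsf R$ we have $q_{j,i,l}=0$ for $l>\mu_{j,i}$.
\item[(ii)] Over $\mathsf R/\p$ we have $X_j\in\hn$. In $\mathsf R$ we have $h_{j,i}\in-\varpi_j^ea_{j,i}+p\,\m_{\mathsf R}$.
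\item[(iii)] Suppose that $\lambda$ is concentrated at $(j,1)$ and that $V_\lambda[\mu]$ is a test line. Let $\mathsf R\to\mathcal B$ be a map to a finite flat commutative $\cO$-algebra in which each $q_{j,i,l}$ is divisible by $\varpi_j^l$. Then the polynomials $Q_i:=1+\sum_l(q_{j,i,l}/\varpi_j^l)z^{-l}$ form a tuple of type $(\lambda,\mu_j)$ over $\mathcal B/\p$, for the parameter $\kappa_j$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:good}, the conclusions of Lemma \ref{lem:point} hold in our basis at every point of $\mathsf R$. Since $\mathsf R$ is reduced and flat, they hold over $\mathsf R$. This gives (i). It also shows that $C_j:=v^{-a_j}\Phi_jv^{pa_{j-1}}$ and $E_j^cC_j^{-1}$ have entries in $\mathsf R[[u]]$.

The exponents of $v$ in $C_j$ are congruent modulo $\Z$ to differences of entries of $a_j$. So $C_j-C_j(0)$ has order at least $N/2p$. From
\[
\Xi_j=\lim_l\;C_j\varphi(C_{j-1})\cdots\varphi^l(C_{j-l})\,C_{j-l}(0)^{-1}\cdots C_j(0)^{-1}
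\]
we see that $\varphi(\Xi_{j-1})-1=\sum_{l\ge1}p^{-cl}Z_l$, where $Z_l\in{\rm M}_n(\mathsf R[[u]])$ has order at least $p^{l-1}N/2$. Measure valuations on $\mathsf R[1/p]$ by the lattice $\mathsf R$. Then
\begin{equation}\label{eq:error}
\varphi(\Xi_{j-1})-1\quad\text{has valuation at least }N/4-c\text{ on the disc }\val(v)\ge1/2 .
\end{equation}
Put
\[
Y_j:=v^{a_j}\Xi_jC_j(0)=\Phi_jv^{pa_{j-1}}\varphi(\Xi_{j-1}).
\]

(ii) On the circle $\val(v)=1/2$, the matrix $\Phi_jv^{pa_{j-1}}=v^{a_j}C_j$ and its inverse have valuation at least $-c$. So the second expression for $Y_j$ and \eqref{eq:error} give
\[
E_j(\theta Y_j)Y_j^{-1}=X_j+pE_jB_j\diag(a_{j-1})B_j^{-1}+\mathcal E,
\]
where the coefficients of $v^l$ in $\mathcal E$, for $l\le0$, lie in $p^2\mathsf R$. By \eqref{eq:hodge}, $E_j(\theta\Xi_j)\Xi_j^{-1}$ is analytic on the disc $\val(v)\ge1/2$ at every point of $\mathsf R$, and it vanishes at $u=0$. So by the first expression for $Y_j$, the left-hand side is a power series in $v$ whose constant term is upper triangular with diagonal $E_j(0)a_j$. This proves the first claim. By \eqref{eq:smith}, the diagonal entries of $E_jB_j\diag(a_{j-1})B_j^{-1}$ are divisible by $v^e$ modulo $\m_{\mathsf R}$. This proves the second claim.

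(iii) Put $v=\varpi_jz$ and expand in powers of $z-1$. The exponents $\kappa_{j,i}+pa_{j-1,i}$ are bounded by $c$. By \eqref{eq:weier} and \eqref{eq:error}, a unit of $\mathcal B[1/p]$ times $(Y_j)_{1i}$ lies in $\mathcal B[[z-1]]$ and is congruent modulo $\p$ to $z^{\kappa_{j,i}+pa_{j-1,i}}Q_i$. By \eqref{eq:hodge}, the Wronskian of any $k$ of the $(Y_j)_{1i}$ vanishes at $z=1$ to order at least $\lambda_n+\dots+\lambda_{n-k+1}$. This holds at all points of $\mathsf R$, hence over $\mathsf R[1/p]$, and hence over $\mathcal B$. Reducing modulo $\p$ gives the required divisibility of $\mathcal W_B$.
\end{proof}

\begin{prop}\label{prop:smooth}
The nonzero rings $R^{0,\psi}$ are formally smooth over $\cO$. Their special fibres all have the same tangent space $\mathfrak T\subset Z^1(G_K,\ad\brho)$, and $\mathfrak T$ has codimension $m$.
\end{prop}

\begin{proof}
A tangent vector of $R^{0,\psi}/\p$ gives matrices $B_j$ over $\F[\epsilon]$. By Proposition \ref{prop:galois}, the first row $y$ of $B_j$ is integral, and $v^e\nabla_jB_j=X_jB_j$ with $X_j\in\hn$. So $\Wr_j(y)B_j^{-1}$ is integral, and modulo $v$ its $k$-th row is the first row of $X_j(0)^{k-1}$. Hence $\Wr_j(y)B_j^{-1}\in\Iw$. We conclude that $B_j=(1+\epsilon Z_j)\ov B_j$ with
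\[
Z_j\in\mathcal T_j:=\Lie\Iw+\{\Wr_j(y')\ov B_j^{-1}:y'\in\F[[v]]^n\}.
\]
If $y'$ lies in the row lattice of $\ov B_j$, the same computation gives $\Wr_j(y')\ov B_j^{-1}\in\Lie\Iw$. So $\dim\mathcal T_j/\Lie\Iw\le e\binom n2$ by \eqref{eq:smith}.

Changes of basis act through the map $\partial:(Y_j)\mapsto(\ov\Phi_j\varphi(Y_{j-1})\ov\Phi_j^{-1}-Y_j)$. By \eqref{eq:contract} it is a bijection of $\hn^J$ onto itself. For constant diagonal $Y$ we have $\ov\Phi_jY\ov\Phi_j^{-1}=\Wr_j(y_jY)\ov B_j^{-1}$. So $\partial$ maps $(\Lie\Iw)^J$ to $\bigoplus\mathcal T_j$. Its kernel has dimension at most $h^0:=\dim H^0(G_\infty,\ad\brho)$. Hence its cokernel has dimension at most $d\binom n2+h^0$.

Let $\mathfrak T$ be the space of cocycles whose class in $H^1(G_\infty,\ad\brho)$ comes from this cokernel. It does not depend on $\psi$. By Lemma \ref{lem:basic}(ii),
\[
\dim\mathfrak T\le(n^2-h^0)+d\tbinom n2+h^0,
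\]
which is the dimension of $R^{0,\psi}/\p$. All the assertions follow.
\end{proof}

\section{Abstract setting}\label{sec:abstract}

\subsection{Assumptions}

Let $R$ be a power series ring in finitely many variables over $R^\square$. Let $M$ be a nonzero finitely generated right $R[[\GL_n(\cO_K)]]$-module. For a representation $V$ of $I$ put $M(V):=M\otimes_{\cO[[I]]}V$. We assume:
\begin{enumerate}
\item[(i)] $M$ is projective as a pseudocompact $\cO[[\GL_n(\cO_K)]]$-module;
\item[(ii)] for all small $\lambda$ and all $\psi$, the action of $R^\square$ on $M(V_\lambda\otimes\psi)$ factors through $R^{\lambda,\psi}$;
\item[(iii)] each $M(\psi)$ is zero or maximal Cohen--Macaulay over $R\otimes_{R^\square}R^{0,\psi}$.
\end{enumerate}
We define $\pi$ by $\pi^\vee:=M/\m_RM$.

\subsection{Consequences of the assumptions}

By Proposition \ref{prop:smooth} we can choose one sequence $s$ in $\m_R$ that gives coordinates on every nonzero $R\otimes_{R^\square}R^{0,\psi}$. Then $R/(s)$ is a power series ring over $\cO$ in $m$ variables. Put $\Omega:=M/(s)M$.

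\begin{lem}\label{lem:Omega}
There is an integer $r\ge1$ with the following property. The module $\Omega$ is free over $\Lambda_\cO$, with a basis consisting of $r$ eigenvectors of $H$ for each character $[w\kappa]$, $w\in W$. Moreover $\m_R$ kills $\Omega\otimes_{\Lambda_\cO}\F$, and $\pi^{I_1}\cong\bigoplus_w[w\kappa]^{\oplus r}$.
\end{lem}

\begin{proof}
Let $\mathcal C:=\{[w\kappa]:w\in W\}$. By (ii) and Lemma \ref{lem:point}, $M(\chi)=0$ for $\chi\notin\mathcal C$. By (iii), $M(\chi)$ is free of some rank $r_\chi$ over $\cO[[s]]$. So $s$ is a regular sequence on $M\otimes_{\Lambda_\cO}\F=\bigoplus_\chi M(\chi)/\p$. A map of projective pseudocompact $\Lambda_\cO$-modules that is injective modulo the radical is split injective. Hence $s$ is $M$-regular and $\Omega$ is projective. It remains to show that $r_\chi$ is constant on $\mathcal C$.

The invariants of $(\Omega/\p)^\vee$ under the first congruence subgroup form an injective $\GL_n(k_K)$-module. Its $I_1$-invariants are $\bigoplus\chi^{\oplus r_\chi}$. Let $\mathcal I$ be an indecomposable summand, with socle of highest weight $\xi$. Then $[\xi]\in\mathcal C$, so by \eqref{eq:digit1} each $\xi_j$ is at distance at least $N-c$ from the walls of its alcove. For such weights, $\mathcal I$ is the tensor product over $j$ of the injective hulls for the first Frobenius kernel \cite{Ch,Ja1}. By \cite[II.11]{Ja2}, its formal character is the Steinberg character times a $W$-invariant character $\phi$ with non-negative coefficients. The character of $\mathcal I^{I_1}$ is then $\phi|_H$.

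Every weight $\nu$ of $\phi$ therefore has $[\nu]\in\mathcal C$. By \eqref{eq:digit1}, the entries of each $\nu_j$ are far apart modulo $p$. By \eqref{eq:digit1} again, the characters $[w\nu]$ are pairwise distinct. So each $W$-orbit of weights of $\phi$ maps bijectively onto $\mathcal C$, and the multiplicity is constant.
\end{proof}

In such a basis, an element $x\in R$ acts by a matrix over $\Lambda_\cO$. Let $x_w\in{\rm M}_r(\Lambda_\cO)$ be the diagonal block for $[w\kappa]$. Its entries are $H$-invariant. By \eqref{eq:digit2}, their symbols of order at most $2D$ have weight zero, and the off-diagonal blocks lie in $\Fil^{>2D}$. Hence
\begin{equation}\label{eq:hom}
x\mapsto x_w\text{ is a ring homomorphism modulo }\Fil^{>2D}.
\end{equation}
Let $\lambda$ be small and suppose that $V_\lambda[w\mu]\ne0$. Again by \eqref{eq:digit2},
\begin{equation}\label{eq:fibre}
\Omega\otimes_{\cO[[I]]}\big(V_\lambda\otimes[w(\kappa-\mu)]\big)=V_\lambda[w\mu]^{\oplus r},
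\end{equation}
and $x$ acts on this module by $x_w$. The action of $R^\square$ on it factors through $R^{\lambda,[w(\kappa-\mu)]}$. Since $I_1$ acts trivially on $V_\lambda/\p$, the ideal $\m_R$ acts on it by zero modulo $\p$.

\section{On the graded module and the Hilbert series of $\pi$}

\subsection{The action of the deformation ring}

Using the polynomials of \eqref{eq:beta}, put $b_{j,k,l}:=\beta_{k,l}(\kappa_j;(q_{j,i,s})_{i,s})\in R^\square$. Let $\mathbf x$ be the family of all $b_{j,k,l}$ with $1\le l<ke$ together with all $h_{j,i}$. It has $m$ members, and it does not depend on $M$.

\begin{prop}\label{prop:symbols}
Let $w\in W$ and $l\le D$. Then $(q_{j,i,l})_w$ and $(b_{j,k,l})_w$ lie in $\Fil^l$, and $(h_{j,i})_w$ lies in $\Fil^e$. Their symbols are the following scalar matrices, taken in the $j$-th factor of $\bU$ and for the parameter $w_j\kappa_j$:
\[
[(q_{j,i,l})_w/\varpi_j^l]=\sq_{w_j(i),l},\qquad[(b_{j,k,l})_w/\varpi_j^l]=\sfb_{k,l},\qquad[(h_{j,i})_w/\varpi_j^e]=\sh_{i'}-(w_j\kappa_j)_{i'},
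\]
where $i':=w_{j+1}(i)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:galois}(i) and \eqref{eq:fibre}, every entry of $(q_{j,i,l})_w$ kills $V_\lambda[\mu']$ whenever $\lambda$ is small and $\mu'_{j,w_j(i)}<l$. By (S1) its symbol does too. Lemma \ref{lem:vanish}(ii) then shows that the entry lies in $\Fil^l$, and that its symbol in order $l$ lies in $\mathcal S_{w_j(i),l}$. So by Proposition \ref{prop:MTV}(i), the matrix
\[
\Delta_l:=[(q_{j,i,l})_w/\varpi_j^l]-\sq_{w_j(i),l}
\]
has entries in $\mathcal S_{w_j(i),l}$.

Take a test line $V_\lambda[w\mu]$ in the $j$-th factor. Let $\mathcal B\subset{\rm M}_r(\cO)$ be the commutative algebra generated by the image of $R^\square$ and the operators $q_{j,i,l}/\varpi_j^l$ on \eqref{eq:fibre}. By Proposition \ref{prop:galois}(iii) and Proposition \ref{prop:MTV}(ii), the $q_{j,i,l}/\varpi_j^l$ and the eigenvalues of the $\sq_{w_j(i),l}$ both give tuples of type $(\lambda,\mu_j)$ over $\mathcal B/\p$. They agree by Lemma \ref{lem:type}. So the entries of $\Delta_l$ kill all test lines.

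Proposition \ref{prop:unique} now gives $\Delta_1=0$. Since $R$ is commutative, \eqref{eq:hom} shows that the entries of $[(q_{j,i,l})_w/\varpi_j^l]$ commute with $\sq_{w_j(i),1}$. So do the entries of $\Delta_l$. Proposition \ref{prop:unique} gives $\Delta_l=0$. The statement for $b_{j,k,l}$ follows from \eqref{eq:beta}.

By Proposition \ref{prop:galois}(ii), $h_{j,i}$ acts on \eqref{eq:fibre} as $-\varpi_j^ea_{j,i}$ modulo $p\p$. By \eqref{eq:a},
\[
-a_{j,i}\equiv(w_j\mu_j)_{i'}-(w_j\kappa_j)_{i'}\pmod p .
\]
Now (S1) and Lemma \ref{lem:vanish}(i) show first that $(h_{j,i})_w\in\Fil^e$, and then that its symbol is as stated.
\end{proof}

\begin{prop}\label{prop:generate}
The members of $\mathbf x$ are linearly independent in the cotangent space of $R^\square/\p$. They cut out each $R^{0,[w\kappa]}/\p$, and $\m_R=(\p,s,\mathbf x)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:galois}, $\mathbf x$ vanishes on $R^{0,[w\kappa]}/\p$, which is smooth of codimension $m$. So it suffices to prove the first assertion. That assertion does not involve $M$. By \S\ref{sec:global} there is a module $M$ with $r=1$, and we use such a module.

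Fix $w$. Let $z\in R$, and suppose that $z_w\in\Fil^\tau$ with $\tau\le D$. By \eqref{eq:hom} and Proposition \ref{prop:symbols}, the symbol of $z_w$ commutes with every $\sG_{w_j\kappa_j}$. By Proposition \ref{prop:hitchin}(ii), we can subtract from $z$ an element of $\cO[\mathbf x]$ so that $z_w\in\Fil^{>\tau}$. After finitely many steps we see that $R$ and $\F[\mathbf x]$ have the same image in $\Lambda/\Fil^{>D}$.

By Proposition \ref{prop:hitchin}(i), this image is the polynomial ring on $\mathbf x$ modulo the monomials of weighted degree greater than $D$. Each member of $\mathbf x$ has weighted degree at most $D$. So $\mathbf x$ is a basis of the cotangent space of a quotient of $R/\p$, which proves the claim.
\end{proof}

\subsection{The graded module}

\begin{thm}\label{thm:main}
Let $\brho$ be Wronskian of generic exponent $\kappa$, and let $M$ satisfy assumptions (i)--(iii). Then the Koszul complex of $\mathbf x$ on $\Omega/\p$ is a minimal free resolution of $\pi^\vee$ over $\Lambda$, and
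\[
\gr_\m(\pi^\vee)\cong\bigoplus_{w\in W}\Big([w\kappa]\otimes\bigotimes_{j\in J}U(\fa)/\sG_{w_j\kappa_j}U(\fa)\Big)^{\oplus r}.
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:generate}, the homology of the complex in degree zero is $\pi^\vee$. Filter the complex using Lazard's filtration, shifted by the orders of the members of $\mathbf x$. By Proposition \ref{prop:symbols} and (S2), the associated graded complex is a direct sum of Koszul complexes. For each $w$ there are $r$ copies of the Koszul complex of the sets $\sG_{w_j\kappa_j}$, acting on $U(\fa)^{\otimes J}$ by left multiplication. These are exact in positive degrees, by the PBW filtration and Proposition \ref{prop:hitchin}(i).

The filtrations are complete. So the original complex is a resolution, and $\gr(\pi^\vee)$ is the stated module for the filtration induced from $\Omega$. The resolution is minimal by Lemma \ref{lem:Omega}.

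It remains to see that this filtration is the $\m$-adic one. Write $\fa$ as the sum of its scalar and trace-free parts. The scalar part is central. It is spanned by the $\sfb_{1,l}$ with $l<e$ and by $\sum_i\sh_i$, so it kills $\gr(\pi^\vee)$. The trace-free part is generated as a Lie algebra by the $\sE_{a,a+1}$, which have degree one. Hence
\[
\Fil^{a/n}\pi^\vee=\pi^\vee\m^a+\Fil^{(a+1)/n}\pi^\vee\quad\text{for all }a.
\]
Since $\pi^\vee\m^a$ is closed, $\Fil^{a/n}\pi^\vee=\pi^\vee\m^a$.
\end{proof}

\begin{cor}\label{cor:main}
Keep the assumptions of Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] The Hilbert series of $\gr_\m(\pi^\vee)$ is given by the formula of Theorem \ref{thm:A}.
\item[(ii)] For a character $\chi$ of $I$, the dimension of $\Ext^i_I(\chi,\pi)$ is $r\binom mi$ if $\chi$ occurs in $\pi^{I_1}$, and zero otherwise.
\item[(iii)] The $\Lambda$-module $\pi^\vee$ is Cohen--Macaulay of dimension $d\binom n2$, and $M$ is flat over $R$.
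\end{enumerate}
\end{cor}

\begin{proof}
(i) The Lie algebra $\fa$ has dimension $n$ in each degree $1,\dots,ne$. The element $\sfb_{k,l}$ has degree $nl$, and each $\sh_i$ has degree $ne$. Now take the Euler characteristic of the graded Koszul complex.

(ii) This is read off from the minimal resolution.

(iii) The $\Lambda$-dual of the resolution has as associated graded the Koszul complex for right multiplication. So $\Ext^i_\Lambda(\pi^\vee,\Lambda)=0$ for $i\ne m$, and the dimension is $dn^2-m$. The sequence consisting of $s$, a generator of $\p$ and $\mathbf x$ is a regular system of parameters of $R$, and it is $M$-regular. Hence $\operatorname{Tor}_1^R(\F,M)=0$, and the pseudocompact $R$-module $M$ is flat.
\end{proof}

\begin{rem}\label{rem:mult}
The weight zero part of $U(\fa)$ in degree $n$ has dimension $2^n-1$. So for $\chi$ occurring in $\pi^{I_1}$, the multiplicity of $\chi$ in $\pi[\m^{n+1}]/\pi[\m]$ is
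\[
rf(2^n-2n)\quad\text{if }e=1,\qquad rf(2^n-n-1)\quad\text{if }e\ge2 .
\]
It vanishes only when $n=2$ and $e=1$. In that case its vanishing is the key input of \cite{BHHMS1,DL}, and it is assumption (ii) of \cite{BHHMS5}.
\end{rem}

\section{Global arguments}

We show that Wronskian representations are plentiful, and that modules satisfying our assumptions exist. This section uses only \S3.

\subsection{Density of Wronskian representations}

Fix characters $\ov\chi_i$ of $G_K$ with $\ov\chi_i|_{I_K}=\prod_j\omega_j^{\kappa_{j,i}+e(i-1)}$. Their $\varphi$-modules have matrices $t_{j,i}v^{\kappa_{j,i}+e(i-1)}$ with $t_{j,i}\in\F^\times$. Consider tuples of upper triangular matrices $B_j$ such that
\begin{itemize}
\item the $i$-th row of $B_j$ is divisible by $v^{e(i-1)}$ and has diagonal entry $t_{j,i}v^{e(i-1)}$;
\item the matrix $X_j:=v^e(\nabla_jB_j)B_j^{-1}$ is integral, so that $X_j\in\hn$.
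\end{itemize}
Let $\mathcal Z$ be the space of such tuples, modulo left multiplication by integral upper unipotent matrices.

\begin{prop}\label{prop:dense}
The space $\mathcal Z$ is an irreducible variety of dimension $d\binom n2$. The $\varphi$-modules $(B_jv^{\kappa_j})$ that it parametrizes are exactly those of the successive extensions of $\ov\chi_1,\dots,\ov\chi_n$, in this order, with $\ov\chi_1$ a quotient. The points of a nonempty open subset of $\mathcal Z$ are Wronskian. Every Wronskian representation of exponent $\kappa$ is such an extension, for some choice of the $\ov\chi_i$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We extend the action of $G_\infty$ to $G_K$ by successive approximation, in the manner of \cite{CL}. View $v$ in the tilt of $\mathbb C_p$. For $g\in G_K$ we have $g(v)=\varepsilon_gv$ with $\ord_v(\varepsilon_g-1)>e$. Put $\Phi_j:=B_jv^{\kappa_j}$. Then
\[
g(\Phi_j)\Phi_j^{-1}=\sum_{l\ge0}(\varepsilon_g-1)^l\Big(\tbinom\theta l\Phi_j\Big)\Phi_j^{-1}.
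\]
For $0<l<p$, the matrix $v^{el}(\binom\theta l\Phi_j)\Phi_j^{-1}$ lies in $\hn$, because $X_j$ does. The terms with $l\ge p$ have order at least $ep-c$. So $\|g(\Phi_j)\Phi_j^{-1}-1\|_j\ge N/p$.

The estimate \eqref{eq:contract} holds for these $\Phi_j$. Hence the equations $T_j\,g(\Phi_j)=\Phi_j\varphi(T_{j-1})$ have a unique solution with $\|T_j-1\|_j\ge N/p$. By construction and uniqueness, the solutions are upper triangular, form a continuous cocycle in $g$, and are trivial on $G_\infty$. So each point of $\mathcal Z$ comes from a successive extension over $G_K$.

\textbf{Step 2.} We argue by induction on $n$. Fix the lower right block of $B_j$ of size $n-1$, and let $\mathcal L\subset v^e\F[[v]]^{n-1}$ be its row lattice. The possible first rows correspond to the kernel of $v^e(\nabla_j-\kappa_{j,1})$ on $\F[[v]]^{n-1}/\mathcal L$. By genericity, $\nabla_j-\kappa_{j,1}$ is invertible modulo $v^N$. So the cokernel is $(\F[[v]]/v^e)^{n-1}$, and the kernel has dimension $e(n-1)$. Hence $\mathcal Z$ is an iterated vector bundle of the stated dimension.

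If a choice of first rows gives a split extension of $\varphi$-modules, then the splitting is integral by \eqref{eq:contract}. The rows then lie in $\mathcal L$. So the first rows give a space of extension classes of dimension $d(n-1)$, and all of these come from $G_K$ by Step 1. By the Euler characteristic formula, the group of extensions over $G_K$ also has dimension $d(n-1)$. So every extension arises.

\textbf{Step 3.} Consider the open set where the first row $y_j$ of each $B_j$ consists of units and the superdiagonal of $X_j(0)$ has no zero entry. There $B_j\in\Iw(\F)\Wr_j(y_j)$, as in the proof of Proposition \ref{prop:smooth}. A constant diagonal change of basis absorbs the torus part of the left factor into the $y_j$. The remaining factor in $\Iw_1$ does not change the $\varphi$-module. So these points are Wronskian.

Conversely, the proof of Lemma \ref{lem:basic}(i) moves any $(\Wr_j(y_j))$ into this open set, for suitable $t_{j,i}$. Rescaling the $y_j$ achieves any $t_{j,i}$, so the open set is nonempty. Finally, by Lemma \ref{lem:basic}(ii), a $G_\infty$-equivariant isomorphism between two of the representations in question is $G_K$-equivariant. This gives the last assertion.
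\end{proof}

\subsection{Global setting}\label{sec:global}

Let $\brho$ be Wronskian of generic exponent $\kappa$. By Proposition \ref{prop:dense} and the vanishing of the relevant $H^2$, it has an ordinary lift of type $(0,[\kappa])$. This lift is potentially crystalline by Lemma \ref{lem:point}, and so it is potentially diagonalizable \cite[Lemma 1.4.3]{BGGT}. Also $p\nmid2n$. We can therefore apply the construction of \cite[\S2]{CEG} to $\brho\otimes\omega^{1-n}$ and the corresponding twist of this lift.

The construction provides a definite unitary group, a suitable globalization $\ov r$ in the sense of that paper, a tame level, a coefficient system $\mathbb W$, and a patched module $M_\infty$ over a ring $R_\infty$. These are the data used in \eqref{eq:pi}. We have $M_\infty/\m_{R_\infty}\cong\pi^\vee$.

The ring $R_\infty$ is a power series ring over the completed tensor product of three kinds of factors. These are $R^\square$, copies of $R^{0,[\kappa]}$ at the other $p$-adic places, and a formally smooth ring at an auxiliary place. By Proposition \ref{prop:smooth}, $R_\infty$ is a power series ring over $R^\square$.

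By \cite[Proposition 2.10]{CEG}, $M_\infty$ is finite projective over $S_\infty[[\GL_n(\cO_K)]]$, where $S_\infty$ is a power series ring over $\cO$. This gives assumption (i). By \cite[Lemmas 4.17 and 4.18]{CEG}, the patched module of a locally algebraic type is supported on the corresponding potentially semistable deformation ring and is maximal Cohen--Macaulay over it. In the potentially crystalline case it has rank one on its support after inverting $p$. This gives assumptions (ii) and (iii), with $r=1$.

Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} therefore hold for $\pi$. They also hold, with some $r\ge1$, at any other tame level for which the patched module satisfies the assumptions of \S\ref{sec:abstract}.

\end{document}
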